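\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\E{\mathbb{E}}
\renewcommand\P{\mathbb{P}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\LL{\mathcal{L}}
\newcommand\DD{\mathcal{D}}
\newcommand\II{\mathcal{I}}
\newcommand\eps{\varepsilon}
\newcommand\SL{\operatorname{SL}}
\newcommand\ASL{\operatorname{ASL}}
\newcommand\vol{\operatorname{vol}}
\newcommand\poi{\mathrm{poi}}
\newcommand\qc{\mathrm{qc}}
\newcommand\res{\mathrm{res}}
\newcommand\sing{\mathrm{sing}}

\begin{document}

\title{The structure of affine-invariant point processes}
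\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A problem of Marklof asks for the random subsets of $\R^d$ whose law is invariant under all volume-preserving affine maps. The known point processes of this kind are assembled from Poisson processes and from random cut-and-project sets. We show that if $d \geq 3$ then every ergodic example which is uniformly discrete, or which merely has a non-dense difference set, is a subset of a cut-and-project set built from a homogeneous random lattice.

For a general ergodic example we obtain a decomposition into a Poisson process, a part which is covered by cut-and-project sets, and a residual part with the pair correlation of a Poisson process. Both results rest on a theorem about finite sets: $N$ points which determine $O(N)$ directions, and which do not concentrate on a plane, have $O(N)$ differences.
\end{abstract}

\maketitle

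\section{Introduction}

\textsc{Invariant point processes.} Suppose that one looks at a discrete set in $\R^d$ through a long thin tube with a random position and direction, and then applies a linear map to make the tube round. The random sets which arise in the limit govern the free path lengths in the Lorentz gas, and in many of the cases which are understood they have a very large group of symmetries; see \cite{marklof,ms-lattice,ms-quasi}. This has led to the question of what such symmetry implies on its own.

Throughout the paper $d \geq 2$, and $G := \ASL_d(\R) = \SL_d(\R) \ltimes \R^d$.

\begin{definition}[Invariant processes]
A \emph{point process} is a random locally finite set $\Pi \subseteq \R^d$. We say that it is \emph{invariant} if its law is preserved by $G$ and its \emph{intensity} $\lambda := \E|\Pi \cap [0,1)^d|$ is finite. We say that it is \emph{ergodic} if it is invariant and its law is ergodic for $G$.
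\end{definition}

The most obvious example is the Poisson process. The others come from lattices.

\begin{definition}[Cut-and-project sets]
A \emph{grid} is a translate of a lattice. If $m \geq 0$, if $\LL \subseteq \R^d \times \R^m$ is a grid and if $W \subseteq \R^m$ is compact then we call
\[ \Lambda(\LL,W) := \{x \in \R^d : (x,y) \in \LL \mbox{ for some } y \in W\} \]
a \emph{cut-and-project set}. We let $G$ act on $\R^d \times \R^m$ through the first factor. A random grid is \emph{homogeneous} if its law is the $H$-invariant probability measure on a closed orbit of some closed group $H$ with $G \subseteq H \subseteq \ASL_{d+m}(\R)$.
\end{definition}

Cut-and-project sets are the standard model for quasicrystals. The differences of $\Lambda(\LL,W)$ lie in the locally finite set $\Lambda(\LL - \LL, W - W)$. In particular $\Lambda(\LL,W)$ is \emph{uniformly discrete}, meaning that the distances between its points are bounded below.

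\textit{Examples.} If $\LL$ is a homogeneous random grid then $\Lambda(\LL,W)$ has a $G$-invariant law. These processes were introduced by Marklof and Str\"ombergsson \cite{ms-quasi}; when $m = 0$ they are just random grids. One obtains further examples by taking independent unions, or by thinning. The thinning might be done by tossing a coin at each point, but there are less obvious ways. For instance one may identify a random grid with $\Z^d$, choose a uniformly random quadratic polynomial $P : \Z^d \to \R/\Z$, and keep the points at which $P$ lies in a fixed arc.

\textsc{The classification problem.} Marklof has asked for a classification of the $G$-invariant laws on subsets of $\R^d$; see \cite{marklof} and the problem list \cite{adiceam}. Solan, Solomon and Weiss \cite{ssw} studied the topological side of this question, determining the minimal sets for the action of $G$ on closed subsets. R\"uhr, Smilansky and Weiss \cite{rsw} classified the invariant laws which are carried by irreducible cut-and-project sets. Fraczyk and Machado \cite{fm} described the $\ASL_d(\Z)$-invariant random subsets of $\Z^d$, $d \geq 3$, in terms of random polynomials, and they conjectured that an invariant point process in $\R^d$ always decomposes into a Poisson part and a quasicrystalline part.

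In both \cite{rsw} and \cite{fm} a lattice is present from the outset. Our aim is to produce one. The following is our main result.

\begin{theorem}[Dense or quasicrystalline]\label{main}
Let $d \geq 3$, and let $\Pi$ be an ergodic point process in $\R^d$ of positive intensity. Then exactly one of the following holds.
\begin{itemize}
\item[(i)] Almost surely $\Pi - \Pi$ is dense in $\R^d$.
\item[(ii)] There are an integer $m \geq 0$, a compact set $W \subseteq \R^m$ and a homogeneous random grid $\LL \subseteq \R^{d+m}$, coupled with $\Pi$ so that $(\Pi,\LL)$ has a $G$-invariant law, such that almost surely $\Pi \subseteq \Lambda(\LL,W)$.
\end{itemize}
In particular $\Pi$ is almost surely uniformly discrete if and only if \textup{(ii)} holds.
\end{theorem}

\textit{Remarks.} Thus in dimension three and higher there are no uniformly discrete solutions to Marklof's problem beyond those of Marklof and Str\"ombergsson and their thinnings. The examples above show that the inclusion in (ii) cannot be replaced by an equality, although $\Pi$ does of course have positive relative density in $\Lambda(\LL,W)$. We do not require the projection of $\LL$ to $\R^m$ to be dense, and indeed we cannot, on account of examples such as the union of two independent translates of one random lattice.

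\textsc{General processes.} To say something about case (i) we need two more notions. The \emph{autocorrelation} of a locally finite set $Y$ is the vague limit
\begin{equation}\label{autocorr}
\gamma_Y := \lim_{R \to \infty} \frac{1}{\vol(B_R)} \sum_{x \in Y \cap B_R} \sum_{x' \in Y} \delta_{x' - x},
\end{equation}
when this exists. Here $B_R$ is the open ball of radius $R$ about $0$. For a Poisson process of intensity $\lambda$ it is almost surely $\lambda\delta_0 + \lambda^2\vol$. If $\Pi$ has intensity $\lambda > 0$ then its \emph{reduced Palm measure} is the probability measure $\mu^!$ defined by
\begin{equation}\label{palm}
\E \sum_{x \in \Pi} f\big(x, (\Pi \setminus \{x\}) - x\big) = \lambda \iint f(x,Y) \, d\mu^!(Y)\, dx.
\end{equation}
We call $\Pi$ \emph{singular} if it is empty, or if $\mu^!$ is singular with respect to the law of $\Pi$. Informally, one can detect that a point has been deleted from a given place.

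\begin{theorem}[Decomposition theorem]\label{decomp}
Let $d \geq 3$, and let $\Pi$ be an ergodic point process in $\R^d$. Then there is a partition $\Pi = \Pi_{\poi} \cup \Pi_{\qc} \cup \Pi_{\res}$ into three possibly empty sets, which are measurable and almost surely $G$-equivariant functions of $\Pi$, with the following properties:
\begin{itemize}
\item[(i)] $\Pi_{\poi}$ is a Poisson process independent of $(\Pi_{\qc},\Pi_{\res})$, and $\Pi_{\qc} \cup \Pi_{\res}$ is singular;
\item[(ii)] almost surely, for every $\eps > 0$ there are finitely many cut-and-project sets which cover $\Pi_{\qc}$ apart from a set of upper density less than $\eps$;
\item[(iii)] almost surely $\Pi_{\res}$ has autocorrelation $\lambda_{\res}\delta_0 + \lambda_{\res}^2\vol$, where $\lambda_{\res}$ is its intensity.
\end{itemize}
\end{theorem}

\textit{Remark.} This establishes the decomposition predicted in \cite{fm} as far as pair correlations can see. It falls short of the full conjecture, since we do not show that $\Pi_{\res}$ is empty. We also leave open the case $d = 2$ of both theorems, and the description of all the invariant thinnings of a given $\Lambda(\LL,W)$.

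\textsc{Sets with few directions.} By a \emph{direction} we mean a line through the origin. The direction of a pair of distinct points $x,x'$ is $\R(x'-x)$. Ungar \cite{ungar} in the plane, and Pach, Pinchasi and Sharir \cite{pps} in space, proved sharp lower bounds, linear in $N$, for the number of directions determined by $N$ points. The structure of planar sets with $O(N)$ directions was studied by Elekes \cite{elekes3}. We will need the following statement, whose proof is based on another theorem of Elekes \cite{elekes1}.

\begin{theorem}[Few directions imply few differences]\label{few}
For every $K \geq 2$ there are $\eps, C > 0$ with the following property. Suppose that $A \subseteq \R^d$ is a set of $N$ points which determines at most $KN$ directions, and that no two-dimensional affine plane contains more than $\eps N$ points of $A$. Then $|A - A| \leq CN$.
\end{theorem}

\textit{Examples.} A regular $N$-gon has $N$ directions and $\gg N^2$ differences, so some hypothesis on planes is needed. The set $\{2^i v_j : 1 \leq i \leq n, 1 \leq j \leq k\}$, with generic vectors $v_j$ and with $n$ large, has $O(kN)$ directions, $\gg N^2$ differences and at most $2N/k$ points on a plane. Thus $\eps$ must depend on $K$.

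\section{Notation and quoted results}\label{sec2}

We write $X \ll_K Y$ or $X = O_K(Y)$ if $|X| \leq C_K Y$. The dimension $d$ is fixed, and all constants may depend on it. We write $kA - lA$ for the iterated sumset with $k$ positive and $l$ negative terms. A point of a set is \emph{$r$-isolated} if every other point is at distance at least $r$ from it.

\textsc{Random measures.} For the basic theory we refer to \cite{kallenberg}. A random measure $\eta$ on $\R^k$ is \emph{stationary} if its law is translation-invariant. If it has finite intensity then, by the ergodic theorem, its \emph{density} $\lim_R \eta(B_R)/\vol(B_R)$ exists almost surely and equals $\E(\eta(C) | \II)$. Here $\II$ is the $\sigma$-algebra of translation-invariant events and $C$ is any bounded Borel set of volume one. The density is almost surely positive on the event $\eta \neq 0$.

The density of a point process with a $G$-invariant law is therefore almost surely unchanged by each element of $G$, so for an ergodic process it is the constant $\lambda$. (For the same reason, finiteness of the intensity is automatic for an ergodic law on uniformly discrete sets.) By monotone convergence the density of the $r$-isolated points tends to $\lambda$ as $r \to 0$. A plane contains $O_r(R^2)$ of the $r$-isolated points in $B_R$, and so if $d \geq 3$ we almost surely have
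\begin{equation}\label{planes}
|\Pi \cap B_R| = (\lambda + o(1))\vol(B_R), \qquad \max_{P} |\Pi \cap B_R \cap P| = o(R^d),
\end{equation}
the maximum being over all two-dimensional affine planes $P$.

Mecke's theorem \cite[Theorem 4.1]{lp} states that $\Pi$ is a Poisson process of intensity $\lambda$ if and only if $\E\sum_{x \in \Pi} f(x,\Pi \setminus \{x\}) = \lambda \int \E f(x,\Pi)\, dx$ for all measurable $f \geq 0$.

\textsc{Ergodic theory.} By the Howe--Moore theorem \cite{hm}, an ergodic probability-preserving action of $\SL_d(\R)$ is mixing, and hence so is its restriction to any closed noncompact subgroup. By Ratner's measure classification \cite{ratner}, a random grid of fixed covolume in $\R^{d+m}$ whose law is invariant and ergodic under $G$ is homogeneous. (The group $G$ is connected and is generated by unipotent one-parameter subgroups.)

\textsc{Meyer sets.} A set $D \subseteq \R^d$ is a \emph{Meyer set} if $D - D$ is uniformly discrete and $D$ is relatively dense, that is to say $D + B_R = \R^d$ for some $R$. We use Meyer's structure theorem \cite{meyer} in the form given by Lagarias \cite[Theorem 3.1]{lagarias}.

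\begin{theorem}[Meyer, Lagarias]\label{meyer-thm}
Let $D$ be a Meyer set and let $L$ be the group it generates. Then there are an isomorphism $\phi : L \to \Z^n$ and a linear map $\sigma : \R^d \to \R^n$ such that $\phi - \sigma$ is bounded on $D$.
\end{theorem}

\textsc{Combinatorics.} The Szemer\'edi--Trotter theorem \cite{st} asserts that, for $k \geq 2$, there are $O(n^2/k^3 + n/k)$ lines containing $k$ or more of $n$ given points. The same bound holds for the number of points lying on $k$ or more of $n$ given lines. By generic projection both statements are valid in any real affine or projective space.

\begin{theorem}[Elekes \cite{elekes1}]\label{elekes}
For every $c > 0$ there is $c' > 0$ with the following property. Let $X, Y \subseteq \R$ have at most $n$ elements each, and suppose that we are given at least $cn$ lines of finite nonzero slope, each containing at least $cn$ points of $X \times Y$. Then at least $c'n$ of these lines are parallel, or at least $c'n$ of them are concurrent.
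\end{theorem}

The \emph{additive energy} of $X$ is the number of solutions to $x_1 - x_2 = x_3 - x_4$ in $X$. The Balog--Szemer\'edi--Gowers theorem says that if $|X| \leq N$ and $X$ has energy at least $cN^3$, then some $X' \subseteq X$ has $|X'| \gg_c N$ and $|X' - X'| \ll_c N$. The Pl\"unnecke--Ruzsa inequality says that if $|A - A| \leq C|A|$ then $|kA - lA| \leq C^{k+l}|A|$. See \cite[Chapters 2 and 6]{tv}.

\textsc{Plan of the paper.} In \S\ref{sec3} we use a second moment computation to show that affine-invariant random sets and measures have nothing in between discrete and uniform behaviour. In \S\ref{sec4} we apply this in dimension $d-1$ to the radial projection of $\Pi - \Pi$, and this is where we first need $d \geq 3$. The outcome is that if $\Pi - \Pi$ is not dense then $\Pi$ determines very few directions. In \S\ref{sec5}, which contains no probability and may be read on its own, we prove Theorem \ref{few}. Theorem \ref{main} is deduced in \S\ref{sec6} and Theorem \ref{decomp} in \S\ref{sec7}.

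\section{The second moment in long thin ellipsoids}\label{sec3}

In this section $k \geq 2$. Fix a ball $B \subseteq \R^k$ of volume $s$ about the origin. Let $T_L$ be the ellipsoid obtained from $B$ by applying $\operatorname{diag}(L^{k-1},L^{-1},\dots,L^{-1})$ and then a uniformly random rotation, independent of everything else. An affine-invariant object cannot tell $T_L$ from $B$. On the other hand a fixed nonzero vector is unlikely to fit inside $T_L$, and this makes the second moment easy to estimate. The computation is in the spirit of C\'ordoba's $L^2$ argument for tubes \cite{cordoba}.

\begin{lemma}[Thin ellipsoids]\label{tube}
Let $\eta$ be a stationary random measure on $\R^k$ which gives mass at most $K$ to every unit ball. Let $\rho$ be its density, and put $\alpha := \E\sum_{x \in [0,1)^k}\eta(\{x\})^2$. Then
\[ \limsup_{L \to \infty} \E\, \eta(T_L)^2 \leq \alpha s + s^2\, \E\rho^2. \]
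\end{lemma}

\begin{proof}
Define a measure by $\kappa(U) := \E\int_{[0,1)^k}\eta(x + U)\, d\eta(x)$. Then $\kappa(\{0\}) = \alpha$, and by bounded convergence
\[ \kappa(B_t)/\vol(B_t) \to \E\big(\rho\, \eta([0,1)^k)\big) = \E\rho^2 \]
as $t \to \infty$. By stationarity we have
\[ \E\,\eta(T_L)^2 = \int \phi_L\, d\kappa, \qquad \mbox{where } \phi_L(v) := \E\vol(T_L \cap (T_L - v)). \]
The function $\phi_L$ is continuous, radial and (by convexity) non-increasing along rays. It has $\phi_L(0) = s$ and $\int\phi_L(v)\,dv = s^2$. For fixed $v \neq 0$ we have $\phi_L(v) \leq s\P(v \in 2T_L) \to 0$. Hence, for $0 < u < s$, the set $\{\phi_L > u\}$ is a ball whose radius $t_L(u)$ tends to $0$ as $L \to \infty$.

Given $\eps > 0$, choose $t_0$ so that $\kappa(B_t) \leq (\E\rho^2 + \eps)\vol(B_t)$ for $t \geq t_0$. Then
\[ \int\phi_L\, d\kappa = \int_0^s \kappa(B_{t_L(u)})\, du \leq \int_0^s \kappa(B_{\min(t_L(u),t_0)})\, du + (\E\rho^2 + \eps)s^2. \]
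The last integral tends to $\alpha s$ by dominated convergence.
\end{proof}

We record three consequences.

\begin{lemma}[Invariant closed sets]\label{aff-closed}
Let $S \subseteq \R^k$ be a random closed set whose law is $\ASL_k(\R)$-invariant and is mixing under translations. Suppose that $h := \P(S \cap B = \emptyset) > 0$. Then $\E|S \cap (0,1)^k| \leq 1/hs$.
\end{lemma}

\begin{proof}
Tile $\R^k$ by closed cubes of side $\delta$, and shift the tiling by an independent uniformly random vector. From each cube which meets $S$ select the lexicographically first point of $S$, and let $\eta$ be counting measure on the set of selected points. The product of a mixing action and an ergodic one is ergodic, so $\eta$ has a constant density $\rho$, and $\alpha = \rho$. Thus $\E\,\eta(T_L) = \rho s$, whilst $\eta(T_L) = 0$ with probability at least $h$. Lemma \ref{tube} gives
\[ h\rho^2s^2 \leq \limsup_{L \to \infty}\operatorname{Var}\eta(T_L) \leq \rho s, \]
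and so $\rho \leq 1/hs$. As $\delta \to 0$ we have $\liminf \eta((0,1)^k) \geq |S \cap (0,1)^k|$, and the result follows from Fatou's lemma.
\end{proof}

\begin{lemma}[Invariant diffuse measures]\label{aff-measure}
Let $\xi$ be an atomless random measure on $\R^k$ of finite intensity $\rho$, whose law is $\ASL_k(\R)$-invariant and is ergodic under translations. Then $\xi = \rho\vol$ almost surely.
\end{lemma}

\begin{proof}
Let $\eta$ be the restriction of $\xi$ to $\{x : \xi(x + B_2) \leq K\}$. It gives mass at most $K$ to each unit ball, and it has a constant density $\rho_K$ which increases to $\rho$ as $K \to \infty$. By Lemma \ref{tube} the variance of $\eta(T_L)$ tends to zero. Hence
\[ \E|\xi(B) - \rho s| = \E|\xi(T_L) - \rho s| \leq 2(\rho - \rho_K)s + o_{L \to \infty}(1). \]
It follows that $\xi(B) = \rho\vol(B)$ almost surely. By stationarity the same holds simultaneously for all balls with rational centre and radius, which implies the claim.
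\end{proof}

The third consequence is an analogue of the mean value formulae of Siegel and Rogers; compare \cite{veech}.

\begin{lemma}[Mean number of pairs]\label{pairs}
Let $\Pi$ be an ergodic point process in $\R^d$ of intensity $\lambda$. Then for all measurable $f \geq 0$ we have
\[ \E\sum_{x,x' \in \Pi,\ x \neq x'} f(x,x') = \lambda^2\iint f(x,x')\, dx\, dx'. \]
\end{lemma}

\begin{proof}
Let $\xi$ be counting measure on $\Pi$, and truncate it to $\eta$ as in the last proof. Now $\alpha \leq \lambda$, and $\eta$ has density at most $\lambda$. For any $M$ we have
\[ \E\min(\xi(B),M)^2 = \E\min(\xi(T_L),M)^2 \leq \E\,\eta(T_L)^2 + 2M\,\E(\xi - \eta)(T_L). \]
Letting $L$, then $K$ and then $M$ tend to infinity, we obtain $\E\,\xi(B)^2 \leq \lambda s + \lambda^2s^2$. Thus the left-hand side in the lemma defines a locally finite $G$-invariant measure on pairs of distinct points. Since $G$ is transitive on such pairs, this is $c$ times Lebesgue measure for some $c \leq \lambda^2$. Finally $\lambda s + cs^2 = \E\,\xi(B)^2 \geq \lambda^2s^2$ for all $s$, so $c = \lambda^2$.
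\end{proof}

\section{From linear invariance to affine invariance}\label{sec4}

From now on $d \geq 3$. We write the points of $\R^d$ with nonzero last coordinate as $t(z,1)$, where $t \neq 0$ and $z \in \R^{d-1}$, and we put
\[ C(I,b) := \{t(z,1) : t \in I,\ |z| < b\}. \]
The stabiliser of the last coordinate in $\SL_d(\R)$ fixes $t$ and acts on $z$ as $\ASL_{d-1}(\R)$. Furthermore
\begin{equation}\label{cone}
\operatorname{diag}(R^{-1/(d-1)},\dots,R^{-1/(d-1)},R)\; C(I,R^{d/(d-1)}) = C(RI,1).
\end{equation}
These two observations allow us to apply the results of the last section, with $k = d-1$, to objects which are only invariant under $\SL_d(\R)$.

\begin{proposition}[Closed sets lie on few lines]\label{lin-closed}
Let $D \subseteq \R^d$ be a random closed set whose law is invariant and ergodic under $\SL_d(\R)$, and suppose that $\P(D = \R^d) < 1$. Then there is a constant $C$ such that, for every $R > 0$, the expected number of directions which meet $D \cap B_R \setminus \{0\}$ is at most $CR^d$.
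\end{proposition}

\begin{proof}
There is an open set which $D$ misses with positive probability, and by invariance we may suppose that it contains $(0,\dots,0,1)$. Hence, if $I$ is a sufficiently short compact interval centred at $1$, the closed set
\[ S := \{z \in \R^{d-1} : t(z,1) \in D \mbox{ for some } t \in I\} \]
misses some ball about $0$ with positive probability. Its law is $\ASL_{d-1}(\R)$-invariant, and it is mixing under translations by the Howe--Moore theorem. By Lemma \ref{aff-closed} it has finite intensity.

Write $n(U)$ for the expected number of directions meeting $D \cap U$. This is subadditive and $\SL_d(\R)$-invariant, so by \eqref{cone}
\[ n(C(RI,1)) = \E|S \cap B_{R^{d/(d-1)}}| \ll R^d \]
for all $R > 0$, with a constant depending on the law of $D$. The shell $\{R/2 \leq |v| \leq R\}$ is covered by a bounded number of rotations of sets $C(R'I,1)$ with $R/2 \leq R' \leq R$. We conclude by summing over dyadic shells.
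\end{proof}

\begin{proposition}[Measures which charge no line]\label{lin-measure}
Let $\gamma$ be a random measure on $\R^d \setminus \{0\}$ whose law is invariant and ergodic under $\SL_d(\R)$, with $\E\gamma = c\vol$ for some finite $c$. If almost surely $\gamma$ gives no mass to any direction, then $\gamma = c\vol$ almost surely.
\end{proposition}

\begin{proof}
Let $I$ be a compact interval not containing $0$. The measure
\[ \xi_I(U) := \gamma(\{t(z,1) : t \in I,\ z \in U\}) \]
on $\R^{d-1}$ is atomless and has finite intensity. By the Howe--Moore theorem and Lemma \ref{aff-measure} it is almost surely equal to its mean. Letting $I$ range over intervals with rational endpoints, we see that $\gamma = \E\gamma$ away from the hyperplane on which the last coordinate vanishes. That hyperplane is almost surely $\gamma$-null.
\end{proof}

\begin{lemma}[One point implies many]\label{many}
Let $\Sigma \subseteq \R^d \setminus \{0\}$ be a point process whose law is $\SL_d(\R)$-invariant and whose mean measure is at most a constant times $\vol$. Then for every $\eps > 0$ there is $\delta > 0$ such that
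\[ \P\big(\Sigma \neq \emptyset \mbox{ and } |\Sigma \cap B_{2R}| < \delta R^d\big) \leq \eps \]
for all sufficiently large $R$.
\end{lemma}

\begin{proof}
Almost surely no point of $\Sigma$ has last coordinate zero. We may therefore choose $I = [-a,a] \setminus \{0\}$ so that, with probability at least $1 - \eps/2$, either $\Sigma$ is empty or it meets $C(I,\infty)$. The $z$-coordinates of the points of $\Sigma \cap C(I,\infty)$, counted with multiplicity, form a stationary random measure of finite intensity on $\R^{d-1}$. It has positive density whenever it is nonzero. Hence there is $\delta' > 0$ such that
\[ \P\big(\Sigma \neq \emptyset \mbox{ and } |\Sigma \cap C(I,b)| < \delta' b^{d-1}\big) \leq \eps \]
for all large $b$. Take $b^{d-1} = (R/a)^d$. By \eqref{cone} an element of $\SL_d(\R)$ maps $C(I,b)$ into $B_{2R}$, and the lemma follows.
\end{proof}

\section{Finite sets with few directions}\label{sec5}

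In this section we prove Theorem \ref{few}. The idea is that a typical plane contains only boundedly many of the available directions. Consequently a triangle with a given side in a given plane has boundedly many possible shapes, and so $A$ looks roughly the same from all of its points, up to dilation. Theorem \ref{elekes} is then used to remove the dilations.

We begin with a standard consequence of the Szemer\'edi--Trotter theorem, going back to Beck \cite{beck}. Let $P$ be a set of at most $n$ points and let $M \geq 2$. By summing over dyadic ranges, the number of pairs of distinct points of $P$ whose line contains more than $M$ but at most $L$ points of $P$ is
\begin{equation}\label{beck}
O(n^2/M + nL).
\end{equation}

\begin{lemma}[Most planes are poor]\label{poor}
For every $K \geq 1$ and $\delta > 0$ there is $Q$ with the following property. Let $\DD$ be a set of at most $KN$ directions, and call a two-dimensional subspace \emph{poor} if it contains at most $Q$ elements of $\DD$. Then there is a family of at most $Q$ \emph{exceptional} subspaces such that all but $\delta N^2$ of the ordered pairs of distinct elements of $\DD$ span a subspace which is poor or exceptional.
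\end{lemma}

\begin{proof}
Regard $\DD$ as a set of points in projective space. Let $\theta > 0$ be small in terms of $K$ and $\delta$, and let $Q$ be large in terms of $K$, $\delta$ and $\theta$. If $\theta N < 2$ then every subspace is poor. Otherwise, declare a subspace to be exceptional if it contains more than $\theta N$ elements of $\DD$. By the Szemer\'edi--Trotter theorem there are $O(K^2/\theta^2)$ of these, and by \eqref{beck} there are $O(K^2N^2/Q + K\theta N^2)$ pairs whose span is neither poor nor exceptional.
\end{proof}

With $\DD$ and $Q$ as in the lemma, and for $u \neq 0$, let $E(u)$ be the set of $z \notin \R u$ such that $\R z$ and $\R(z - u)$ belong to $\DD$ and span a poor subspace. These are the possible apexes of a triangle with base $\{0,u\}$. The point $z$ is determined by the two directions $\R z$ and $\R(z-u)$. Once the first has been chosen, the second lies in the poor subspace $\R z + \R u$. Thus
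\begin{equation}\label{apex}
|E(u)| \leq QKN, \qquad E(tu) = tE(u) \quad (t \neq 0),
\end{equation}
and a poor subspace containing $u$ contains at most $Q^2$ points of $E(u)$.

We first prove a version of Theorem \ref{few} in which only a positive proportion of the pairs are constrained. It will be used again in \S\ref{sec7}.

\begin{proposition}[Few directions imply large energy]\label{energy}
For every $K \geq 1$ there is $\eps = \eps(K) > 0$ with the following property. Let $X \subseteq A \subseteq \R^d$, where $|A| \leq N$ and no plane contains more than $\eps N$ points of $A$. Let $\DD$ be a set of at most $KN$ directions, and suppose that at least $N^2/K$ pairs of distinct points $(x,w) \in X \times A$ have their direction in $\DD$. Then $X$ has additive energy $\gg_K N^3$.
\end{proposition}

\begin{proof}
All constants in this proof depend only on $K$, and $\eps$ is chosen last. Note that $\eps N \geq 1$, so that $N$ is large.

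\emph{Step 1: many pairs have many apexes.} By \eqref{beck} there is $M = O(1)$ such that at least $N^2/2K$ of the given pairs lie on lines containing at most $M$ points of $A$. Call these pairs \emph{edges}. By the Cauchy--Schwarz inequality there are at least $N^3/4K^2$ triples $(x,x',w)$ for which $(x,w)$ and $(x',w)$ are edges. At most $MN^2$ of them are collinear, the case $x = x'$ included. Each of the others gives an ordered pair of distinct elements of $\DD$, and each such pair arises from at most $M^2N$ triples.

Apply Lemma \ref{poor} with $\delta := 1/(32K^2M^2)$. At most $Q\eps^2N^3$ triples lie in a translate of an exceptional subspace. If $\eps$ is small there remain at least $N^3/8K^2$ triples with $w - x \in E(x' - x)$. Hence there are at least $N^2/16K^2$ pairs of distinct points $x,x' \in X$ with
\begin{equation}\label{rich}
|A \cap (x + E(x' - x))| \geq N/16K^2.
\end{equation}
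By \eqref{beck} again, there is $M' = O(1)$ such that at least half of these pairs lie on lines containing at most $M'$ points of $A$. Let $\Omega$ be the set of those which do.

\emph{Step 2: these pairs have few directions.} If $(x,x') \in \Omega$ then, by \eqref{rich}, its direction lies in at least $N/(16K^2Q^2)$ of the subspaces spanned by pairs from $\DD$. These subspaces form a set of at most $K^2N^2$ projective lines. By the Szemer\'edi--Trotter theorem, the pairs in $\Omega$ therefore have only $O(N)$ directions. Each direction accounts for at most $M'N$ pairs, and $|\Omega| \gg N^2$. So there are $\gg N$ directions, each of which accounts for $\gg N$ pairs in $\Omega$.

\emph{Step 3: each such direction contains a popular difference.} Fix one of these directions $\R u$, and write the corresponding pairs as $(x_i, x_i + t_iu)$. By \eqref{apex} and \eqref{rich}, the map $w \mapsto (w - x_i)/t_i$ sends $\gg N$ points of $A$ into the set $E(u)$, which has size $O(N)$. Choose a linear functional $\pi$ which is injective on $A \cup E(u)$, and which does not vanish at any nonzero vector of the form
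\begin{equation}\label{three}
(t_j - t_k)x_i + (t_k - t_i)x_j + (t_i - t_j)x_k.
\end{equation}
The graphs of the functions $a \mapsto (a - \pi(x_i))/t_i$ are then $\gg N$ distinct lines, each containing $\gg N$ points of $\pi(A) \times \pi(E(u))$. By Theorem \ref{elekes}, $\gg N$ of them are concurrent or parallel.

Suppose that they all pass through $(a_0,b_0)$. For the indices concerned, the $t_i$ are distinct and $\pi(x_i) = a_0 - b_0t_i$. Then $\pi$ kills the vectors \eqref{three}, which must therefore vanish. It follows that the $x_i$ are collinear, so there are at most $M'\eps N$ indices. This is a contradiction if $\eps$ is small.

Thus $\gg N$ of the $t_i$ have a common value $t$, and the vector $tu$ has $\gg N$ representations as a difference of two elements of $X$. Summing the squares of these numbers over the $\gg N$ directions from Step 2 gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{few}]
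Once again constants depend only on $K$, and $\eps$ is chosen last. Let $\DD$ be the set of all directions determined by $A$. By Proposition \ref{energy} and the Balog--Szemer\'edi--Gowers theorem there is $A_1 \subseteq A$ with $|A_1| \gg N$ and $|A_1 - A_1| \ll N$. We will show that $A$ is covered by $O(1)$ translates of $A_1 - A_1$, after which the theorem follows from the Pl\"unnecke--Ruzsa inequality.

Fix any $x \in A$. Let $Z$ be the set of $w \in A_1 \setminus \{x\}$ for which the line through $x$ and $w$ contains more than $M$ points of $A_1$. We claim that $|Z| \leq |A_1|/10$ for a suitable $M = O(1)$, independent of $x$. To see this, consider the set $P := (A_1 + A_1) \cup (x + A_1)$, which has size $O(N)$. Suppose that a line contains $k$ points of $A_1 + A_1$. The set $A_1$ meets at least $|A_1|/\eps N$ lines parallel to it, so $k|A_1|/\eps N \leq |3A_1| \ll N$. Thus every line contains $O(\eps N)$ points of $P$. The pairs $(x + a, w + a)$ with $a \in A_1$ and $w \in Z$ are distinct, and each lies on a line containing more than $M$ points of $P$. By \eqref{beck} we have $|A_1||Z| \ll N^2/M + \eps N^2$, and the claim follows.

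There are therefore at least $\frac{3}{4}|A_1|^2$ pairs $(w,w')$ from $A_1 \setminus (Z \cup \{x\})$. At most $MN$ of them are collinear with $x$. Each of the others gives a pair $(\R(w - x), \R(w' - x))$ of distinct elements of $\DD$, and no such pair arises more than $M^2$ times. Apply Lemma \ref{poor} with $\delta$ a sufficiently small constant, independent of $x$. For at most $Q\eps^2N^2$ pairs $(w,w')$ the span of these two directions is exceptional, and so it is poor for at least $\frac{1}{2}|A_1|^2$ pairs. For these we have $w - x \in E(w - w')$. In other words the set
\[ \mathcal{T}_x := \{(w - x, w - w') : w,w' \in A_1\} \]
has at least $\frac{1}{2}|A_1|^2$ elements in common with
\[ \mathcal{T} := \{(z,u) : u \in (A_1 - A_1) \setminus \{0\},\ z \in E(u)\}. \]
Now $\mathcal{T}$ does not depend on $x$, and $|\mathcal{T}| \ll N^2$ by \eqref{apex}. A maximal set $F \subseteq A$ for which the sets $\mathcal{T}_x$, $x \in F$, are disjoint thus has size $O(1)$. If $\mathcal{T}_x$ meets $\mathcal{T}_{x'}$ then $x - x' \in A_1 - A_1$. Hence $A \subseteq F + A_1 - A_1$, as required.
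\end{proof}

\section{Proof of the main theorem}\label{sec6}

It remains to pass from finite sets with few differences to a lattice. The link between small difference sets and Meyer's theorem is well known, and has been exploited in \cite{lo} and \cite{konieczny}. We need it for sets which may have large holes, and we need the lattice to be canonical.

\begin{lemma}[A criterion for Meyer sets]\label{criterion}
Suppose that $Y \subseteq \R^d$ has positive density and that $4Y - 4Y$ is locally finite. Then $Y - Y$ is a Meyer set.
\end{lemma}

\begin{proof}
Since $0$ is isolated in $4Y - 4Y$, the sets $2Y - 2Y$ and $Y$ are uniformly discrete. In particular $Y + B_1$ has positive lower density with respect to Lebesgue measure, so there is a finite maximal family of disjoint translates $f + Y + B_1$, $f \in F$. By maximality $F + (Y - Y) + B_2 = \R^d$.
\end{proof}

\begin{lemma}[The canonical grid]\label{canonical}
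To each set $Y \subseteq \R^d$ for which $Y - Y$ is a Meyer set one may attach a finite-dimensional Euclidean space $V$, a grid $\LL \subseteq \R^d \times V$ and a compact set $W \subseteq V$ such that $Y \subseteq \Lambda(\LL,W)$. If $g \in G$ then the triple attached to $gY$ is $(V,g\LL,W)$, up to a linear isometry of $V$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{meyer-thm} to $D := Y - Y$. Since $D$ is relatively dense, $\sigma$ is determined by $\phi$. Let $p : \R^n \to \R^d$ be the linear extension of $\phi^{-1}$. The linear map $p\sigma - \operatorname{id}$ is bounded on $D$, so it vanishes. Put $V := \ker p$ and $v^* := \phi(v) - \sigma(v) \in V$ for $v \in L$. The set $\{(v,v^*) : v \in L\}$ is the image of $\Z^n$ under the isomorphism $z \mapsto (pz, z - \sigma pz)$, so it is a lattice in $\R^d \times V$.

The set $D^*$ is bounded and spans $V$. Give $V$ the Euclidean structure whose unit ball is the unique centred ellipsoid of least volume containing $D^*$. Take $x_0 \in Y$, let $c$ be the centre of the smallest closed ball containing $(Y - x_0)^*$, and set
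\[ \LL := \{(x_0 + v, v^* - c) : v \in L\}, \qquad W := \overline{(Y - x_0)^* - c}. \]
Clearly $Y \subseteq \Lambda(\LL,W)$. Replacing $x_0$ by another point $x_1$ of $Y$ replaces $c$ by $c - (x_1 - x_0)^*$, so $\LL$ and $W$ do not depend on $x_0$. Changing $\phi$ changes the triple only by a linear isometry of $V$. Finally, suppose that $g \in G$ has linear part $g_0$. For $gY$ we may use $\phi g_0^{-1}$, $\sigma g_0^{-1}$ and $gx_0$, and then the construction gives precisely $(V,g\LL,W)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We saw in the introduction that (ii) implies that $\Pi - \Pi$ is locally finite, so the two alternatives exclude one another. Suppose that (i) fails. The closure of $\Pi - \Pi$ is unchanged when $\Pi$ is translated, so its law is invariant and ergodic under $\SL_d(\R)$.

Put $A_R := \Pi \cap B_R$. By Proposition \ref{lin-closed} and Fatou's lemma, almost surely there is a sequence of radii $R \to \infty$ along which $A_R$ determines $O(R^d)$ directions. Here the sequence and the constant depend on $\Pi$. By \eqref{planes}, Theorem \ref{few} and the Pl\"unnecke--Ruzsa inequality there is a constant $C$ such that
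\[ |5A_R - 4A_R| \leq C|A_R| \]
for all large $R$ in this sequence. Choose $r > 0$ so that, for large $R$, the set $A'_R$ of $r$-isolated points of $\Pi$ in $B_R$ has size at least $|A_R|/2$. Let $F$ be a finite subset of $4\Pi - 4\Pi$ of diameter less than $r$. If $R$ is large then $F \subseteq 4A_R - 4A_R$, and so
\[ |F||A'_R| = |F + A'_R| \leq C|A_R|. \]
Thus $|F| \leq 2C$. This shows that $4\Pi - 4\Pi$ is locally finite, and by Lemma \ref{criterion} the set $\Pi - \Pi$ is almost surely a Meyer set.

Apply Lemma \ref{canonical}, and identify $V$ with $\R^m$ by a uniformly random linear isometry. Each step of the construction can be carried out in a Borel manner, starting from an enumeration of $\Pi$. We obtain a random triple $(\Pi,\LL,W)$ with $\Pi \subseteq \Lambda(\LL,W)$, whose law is invariant under $(\Pi,\LL,W) \mapsto (g\Pi,g\LL,W)$ for each $g \in G$. Since $\Pi$ is ergodic, almost every ergodic component of this law has the law of $\Pi$ as its first marginal and is carried by triples satisfying the same inclusion. Pass to such a component. Then $m$, $W$ and the covolume of $\LL$ are almost surely constant, and the law of $\LL$ is invariant and ergodic under $G$. By Ratner's theorem $\LL$ is homogeneous.
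\end{proof}

\section{Proof of the decomposition theorem}\label{sec7}

We prove Theorem \ref{decomp} in two stages, first removing the Poisson part and then the quasicrystalline one. Note that an equivariant subset of an ergodic process is again an ergodic process. We may assume in both stages that $\lambda > 0$.

\textsc{The Poisson part.} Here we compare a process with its reduced Palm measure, as is done in the study of insertion and deletion tolerance \cite{hs}. This stage is also valid when $d = 2$.

\begin{proposition}[Removing the Poisson part]\label{poisson}
An ergodic point process has an equivariant partition $\Pi = \Pi_{\poi} \cup \Pi_{\sing}$ into a Poisson process and an independent singular process.
\end{proposition}

\begin{proof}
The law $\mu$ of $\Pi$ is ergodic under $\SL_d(\R)$, by Mautner's argument. Indeed, write $\tau_v$ for translation by $v$. If $f \in L^2(\mu)$ is $\SL_d(\R)$-invariant then $\|\tau_vf - f\|_2 = \|\tau_{gv}f - f\|_2$ for all $g \in \SL_d(\R)$, and $gv$ can be made arbitrarily small.

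The measure $\mu^!$ is $\SL_d(\R)$-invariant, and so its Lebesgue decomposition takes the form $\theta\mu + \mu'$, with $\theta$ constant and $\mu'$ invariant and singular. Choose a Borel set $\mathcal{G}$ with $\mu(\mathcal{G}) = 1$ and $\mu'(\mathcal{G}) = 0$, and put $a(x,Y) := 1_{\mathcal{G}}(Y - x)$. Define
\[ \Pi_{\poi} := \{x \in \Pi : a(x,\Pi \setminus \{x\}) = 1\}, \qquad \Pi_{\sing} := \Pi \setminus \Pi_{\poi}. \]
This is almost surely equivariant, since $\mu^!(\mathcal{G} \triangle g\mathcal{G}) = 0$ for $g \in \SL_d(\R)$. With $\lambda_1 := \theta\lambda$, equation \eqref{palm} gives
\begin{equation}\label{mecke}
\E\sum_{x \in \Pi_{\poi}} f(x,\Pi \setminus \{x\}) = \lambda_1\int\E f(x,\Pi)\, dx.
\end{equation}

We claim that deleting a point of $\Pi_{\poi}$ does not alter the type of any other point. Let $\Omega$ be the set of pairs $(z,x)$ with $z \in \Pi_{\poi}$ and $x \in (\Pi \setminus \{z\})_{\poi}$. Two applications of \eqref{mecke} give
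\[ \E\sum_{(z,x) \in \Omega} F(z,x,\Pi \setminus \{z,x\}) = \lambda_1^2\iint\E F(z,x,\Pi)\, dz\, dx. \]
If $\mathcal{N}$ is $\mu$-null then, by \eqref{mecke} with $f(z,Y) = 1_{\mathcal{N}}(Y \cup \{z\})$, we have $\Pi \cup \{z\} \notin \mathcal{N}$ for almost all $(z,\Pi)$. The right-hand side above therefore vanishes for $F(z,x,Y) = 1 - a(x,Y \cup \{z\})$. This shows that almost surely $\Omega$ is contained in the set of pairs of distinct points of $\Pi_{\poi}$. By Lemma \ref{pairs} the two sets have the same mean measure $\lambda_1^2\, dz\, dx$. So they coincide, which is the claim.

We may now rewrite \eqref{mecke} as
\[ \E\sum_{x \in \Pi_{\poi}} f(x,\Pi_{\poi} \setminus \{x\},\Pi_{\sing}) = \lambda_1\int\E f(x,\Pi_{\poi},\Pi_{\sing})\, dx. \]
By Mecke's theorem, the conditional law of $\Pi_{\poi}$ given $\Pi_{\sing}$ is Poisson of intensity $\lambda_1$. If $\Pi_{\sing}$ were not singular then we could repeat the argument, and write $\Pi$ as the union of a Poisson process of intensity $\lambda_2 > \lambda_1$ and an independent stationary process. But then $\lambda\mu^! \geq \lambda_2\mu$, contrary to the definition of $\theta$.
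\end{proof}

\textsc{The quasicrystalline part.} Theorem \ref{decomp} follows on applying the next result to $\Pi_{\sing}$.

\begin{proposition}[Removing the quasicrystalline part]\label{split}
An ergodic point process in $\R^d$, $d \geq 3$, has an equivariant partition $\Pi = \Pi_{\qc} \cup \Pi_{\res}$ which satisfies \textup{(ii)} and \textup{(iii)} of Theorem \ref{decomp}.
\end{proposition}

\begin{proof}
By Lemma \ref{pairs} and the ergodic theorem, the limit $\gamma = \gamma_\Pi$ in \eqref{autocorr} exists almost surely, and
\begin{equation}\label{cond}
\gamma(U) = \E\Big(\sum_{x \in \Pi \cap C}|(\Pi - x) \cap U| \,\Big|\, \II\Big), \qquad \E\gamma = \lambda\delta_0 + \lambda^2\vol,
\end{equation}
for any bounded Borel set $C$ of volume one. It follows that $\gamma$ is almost surely $\SL_d(\R)$-equivariant. It is unchanged if $\Pi$ is translated or if one point is removed, so it is also defined and equivariant $\mu^!$-almost surely.

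Call a vector $v \neq 0$ \emph{$c$-heavy} if $\gamma(\{tv : 0 < |t| \leq 1/c\}) \geq c$, and \emph{heavy} if it is $c$-heavy for some $c > 0$. Thus $v$ is heavy exactly when $\gamma(\R v \setminus \{0\}) > 0$. Let $\Pi_{\qc}$ be the set of $x \in \Pi$ such that $\Pi - x$ contains a heavy vector, and put $\Pi_{\res} := \Pi \setminus \Pi_{\qc}$.

\emph{Proof of \textup{(iii)}.} The analogue of \eqref{cond} holds for the autocorrelation $\gamma_{\res}$ of $\Pi_{\res}$, with the same $\sigma$-algebra $\II$. The set of heavy vectors is $\II$-measurable and contains no difference of two points of $\Pi_{\res}$, so it is almost surely $\gamma_{\res}$-null. Since $\gamma_{\res} \leq \gamma$, the restriction of $\gamma_{\res}$ to $\R^d \setminus \{0\}$ gives no mass to any direction. Proposition \ref{lin-measure} shows that this restriction is $\lambda_{\res}^2\vol$. The mass at $0$ is the density $\lambda_{\res}$.

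\emph{Proof of \textup{(ii)} at a single scale.} Fix $0 < \eps < 1$. Given $c,\delta,r > 0$, say that $x \in \Pi_{\qc}$ is \emph{$R$-good} if it is $r$-isolated in $\Pi$ and $(\Pi - x) \cap B_{2R}$ contains at least $\delta R^d$ vectors which are $c$-heavy. Under $\mu^!$, the $c$-heavy points of the configuration form a process to which Lemma \ref{many} applies. Hence we may choose $c$ and $r$, and then $\delta$, so that for all large $R$ the points of $\Pi_{\qc}$ which are not $R$-good have intensity at most $\eps^2$.

Put $A := \Pi \cap B_{3R}$ and $N := \lceil 2\lambda\vol(B_{3R})\rceil$, and let $\DD$ be the set of directions of the $c$-heavy vectors in $B_{2R}$. We have $|\DD| \leq \gamma(B_{2R/c})/c$, which has mean $O_{c,\lambda}(N)$. Choose $K$ large in terms of $\eps,c,\delta$ and $\lambda$, and let $\eps(K)$ be as in Proposition \ref{energy}. By Markov's inequality and \eqref{planes}, for large $R$ the following all hold with probability at least $1 - 3\eps$:
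\begin{itemize}
\item at most $\eps\vol(B_R)$ points of $\Pi_{\qc} \cap B_R$ fail to be $R$-good;
\item $|\DD| \leq KN$;
\item $|A| \leq N$, and no plane contains more than $\eps(K)N$ points of $A$.
\end{itemize}
On this event, Proposition \ref{energy} applies to any set $X$ of at least $\eps\vol(B_R)$ points of $B_R$ which are $R$-good, since we may assume that $\eps\vol(B_R)\delta R^d \geq N^2/K$. By the Balog--Szemer\'edi--Gowers theorem and the Pl\"unnecke--Ruzsa inequality there is $Y \subseteq X$ with $|Y| \gg_K N$ and $|5Y - 4Y| \leq C|Y|$, where $C = C(K)$. The points of $Y$ are $r$-isolated, so just as in \S\ref{sec6}
\begin{equation}\label{sparse}
\mbox{$4Y - 4Y$ has at most $C$ points in any set of diameter less than $r$.}
\end{equation}
Remove such sets one at a time, always taking the first available in some fixed Borel ordering. We obtain a partition $\Pi_{\qc} = Y_0 \cup Y_1 \cup \dots \cup Y_M$, with $M$ independent of $R$, in which $Y_1,\dots,Y_M$ satisfy \eqref{sparse} and $|Y_0 \cap B_R| \leq 2\eps\vol(B_R)$. Off the above event we take $Y_0 = \Pi_{\qc}$. By Lemma \ref{pairs} and the Cauchy--Schwarz inequality,
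\[ \E|Y_0 \cap B_R| \ll_\lambda \eps^{1/2}\vol(B_R). \]

\emph{Passage to the limit.} Translate $(Y_0,\dots,Y_M)$ by an independent uniformly random element of $B_R$, and regard the result as a tuple of counting measures. Their sum has the law of $\Pi_{\qc}$, so the laws of these tuples are tight in the vague topology. Let $(Y'_0,\dots,Y'_M)$ be a subsequential limit in law as $R \to \infty$. It is stationary, and it is a partition of a process with the law of $\Pi_{\qc}$. The intensity of $Y'_0$ is $O_\lambda(\eps^{1/2})$ by Fatou's lemma. A failure of \eqref{sparse} is witnessed by finitely many points and persists when they are perturbed, so $Y'_1,\dots,Y'_M$ satisfy \eqref{sparse}.

By the ergodic theorem all of these sets have densities. By Lemmas \ref{criterion} and \ref{canonical}, each $Y'_j$ with $j \geq 1$ either has density zero or lies in a cut-and-project set. By Markov's inequality, $Y'_0$ has density less than $\eps^{1/4}$ with probability $1 - O_\lambda(\eps^{1/4})$. So with at least this probability $\Pi_{\qc}$ is covered by finitely many cut-and-project sets, apart from a set of upper density less than $\eps^{1/4}$. (This event is analytic, and hence measurable.) Letting $\eps \to 0$ completes the proof.
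\end{proof}

\end{document}
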